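\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand\O{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathsf F}
\newcommand\bp{\mathbf P}
\newcommand\udot{^{\bullet}}
\newcommand\Ob{\operatorname{Ob}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Proj{\operatorname{Proj}}
\newcommand\coker{\operatorname{coker}}
\newcommand\rk{\operatorname{rk}}
\newcommand\ch{\operatorname{ch}}
\newcommand\CF{\operatorname{CF}}
\newcommand\se{\sqrt e\,}
\newcommand\sz{\sqrt{0_E^{\,!}}\ }

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand\theequation{\thesection.\arabic{equation}}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
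\newtheorem{prop}[equation]{Proposition}
\newtheorem{ques}[equation]{Question}
\newenvironment{rmk}{\medskip\noindent\textbf{Remark}.}{\medskip}
\newenvironment{exa}{\medskip\noindent\textbf{Example}.}{\medskip}

\title[Virtual cycles and Euler characteristics]{Virtual cycles and Euler characteristics: Behrend functions for threefolds and Calabi-Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} \noindent
We express the Oh-Thomas virtual cycle of a moduli space of sheaves on a Calabi-Yau 4-fold in terms of a Behrend function. The function lives on the space of obstruction vectors rather than on the moduli space. In particular, the multiplicity of an isolated sheaf is the difference between the weighted Euler characteristics of two general maximal isotropic subspaces of $\PP(\Ext^2)$, one from each ruling.

The same method applies to any perfect obstruction theory. It writes the DT and stable pair invariants of any smooth projective 3-fold, with algebraic insertions and descendants, in terms of weighted Euler characteristics of cut down spaces. This answers a question of Stoppa and Thomas. We also show that a weight depending only on the local structure of the cut down moduli space cannot work, even on $\PP^3$.
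\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between virtual counts of sheaves and Euler characteristics, away from the case of Calabi-Yau threefolds.

Let $X$ be a smooth complex projective threefold. Let $M$ be the Hilbert scheme $I_n(X,\beta)$ of \cite{MNOP} or the space of stable pairs $P_n(X,\beta)$ of \cite{PT}. It has a virtual cycle of dimension $\int_\beta c_1(X)$. If $X$ is Calabi-Yau, Behrend's theorem \cite{Be} says that
$$
\int_{[M]^{vir}}1\ =\ e(M,\chi^B_M),
$$
where $\chi^B_Y$ is an integer-valued constructible function attached to any scheme $Y$. This is what allows the invariants to be studied by cutting $M$ into pieces, as in the proof of the DT/PT conjecture in \cite{Br}.

For other $X$ one integrates insertions
$$
\mu(T)=\pi_{M*}\big(\pi_X^*T\cup\ch_2(\mathbb F)\big),\qquad T\in H^*(X),
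$$
where $\mathbb F$ is the universal 1-dimensional sheaf. Replacing $\ch_2$ by $\ch_j$ gives the descendants. Stoppa and Thomas \cite{ST} proved that the unweighted Euler characteristics of these moduli spaces obey the DT/PT identity on every threefold, and still do so when the curves are required to meet given cycles. At the end of their Section 4 this led them to the following.

\begin{ques}\label{ques}\emph{\cite{ST}}
Is there a version of Behrend's theorem for an arbitrary threefold, in which the invariants with insertions become weighted Euler characteristics of the cut down moduli spaces?
\end{ques}

One can ask the same for the virtual cycles of Calabi-Yau fourfolds \cite{BJ,OT}. We treat both problems.

The most optimistic answer is wrong. In Section \ref{notenough} we cut down a space of stable pairs on $\PP^3$ to a reduced $\PP^1$ whose virtual count is $-1$. So the weight has to see more than the local structure of the moduli space. It turns out that Behrend's function is still the right one, provided we take it on the scheme
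$$
\pi\colon\ \bp:=\Proj\Sym\Ob\longrightarrow M,
$$
where $\Ob$ is the obstruction sheaf. For stable pairs, a point of $\bp$ is a pair $I\udot$ together with a line in $\Ext^1(I\udot,I\udot\otimes\omega_X)_0$. Put $h=c_1(\O_\bp(1))$, and let $c_*$ be MacPherson's Chern class of a constructible function. On a projective scheme, the degree of $c_*$ is the weighted Euler characteristic.

\begin{thm}\label{pot}
Let $M$ be a quasi-projective scheme with a perfect obstruction theory of virtual dimension $d$ and virtual tangent bundle $T^{vir}$. Then in $A_*(M)$,
$$
c(T^{vir})\cap[M]^{vir}\ =\ c_*(1_M)\ +\ (-1)^d\,\pi_*\Big(\frac1{1+h}\cap c_*\big(\chi^B_\bp\big)\Big).
$$
\end{thm}

To answer Question \ref{ques}, let $M$ be $I_n(X,\beta)$ or $P_n(X,\beta)$, with $d=\int_\beta c_1(X)\ge0$. Fix very ample classes $H_1,\ldots,H_d$ on $X$. The conditions of meeting a codimension two linear section of $(X,H_i)$ span a base point free linear system on $M$. Let $Z\subset M$ be the intersection of one general member of each of these $d$ systems.

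Choose a globally generated line bundle $L$ on $M$ such that $\Ob\otimes L$ is globally generated. Let $\bp_{ij}$ be the intersection of $\pi^{-1}(Z)$ with $i$ general members of $|\O_\bp(1)\otimes\pi^*L|$ and $j$ general members of $|\pi^*L|$. Finally define integers $a_{ij}$ by
$$
\sum_{i,j\ge0}a_{ij}\,x^iy^j\ =\ \frac{(1-x)(1-y)}{1-2y+xy}\,.
$$

\begin{thm}\label{three}
For any smooth projective threefold $X$,
$$
\int_{[M]^{vir}}\mu(H_1^2)\cdots\mu(H_d^2)\ =\ e(Z)\ +\ (-1)^d\sum_{i,j}a_{ij}\,e\big(\bp_{ij},\chi^B_\bp\big).
$$
More generally, every primary or descendant invariant with algebraic insertions is a rational linear combination of Euler characteristics of general complete intersections in flag bundles over $M$ and over $\bp$, the latter weighted by $\chi^B_\bp$. The coefficients are given by the universal procedure of Section \ref{insertions}.
\end{thm}

The sum is finite. Its first term is an Euler characteristic of the kind studied in \cite{ST}, and the other terms correct it to a deformation invariant. Pushing them down by $\pi$ writes the whole invariant as a weighted Euler characteristic of $Z$.

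Our main result concerns fourfolds. Let $M$ be a quasi-projective moduli space of stable sheaves on a Calabi-Yau fourfold, with an orientation and even real virtual dimension. Oh and Thomas \cite{OT} represent its virtual tangent complex by a self-dual complex of bundles
$$
T\longrightarrow E\longrightarrow T^*,
$$
where $E$ is an $SO(2n,\C)$ bundle. They define $[M]^{vir}\in A_d\big(M,\Z[\frac12]\big)$, where $d=\rk T-n$. We now put $\bp=\Proj\Sym\coker(T\to E)$. It sits inside the bundle $\PP(E)$ of lines in $E\cong E^*$, and its points are the lines of cocycles representing classes in $\Ext^2(F,F)$.

Let $\rho\colon Q\to M$ be the quadric bundle of isotropic lines $\ell\subset E$. Extend $\chi^B_\bp$ by zero to $\PP(E)$, and write $\se$ for the square root Euler class of Edidin and Graham \cite{EG}.

\begin{thm}\label{four}
In $A_*\big(M,\Z[\frac12]\big)$,
$$
c(T)\cap[M]^{vir}\ =\ \se(E)\cap c_*(1_M)\ -\ (-1)^{\rk T}\rho_*\Big(\se(\ell^\perp\!/\ell)\cap c_*\big(\chi^B_\bp|_Q\big)\Big).
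$$
\end{thm}

So the invariants of Calabi-Yau fourfolds are also combinations of $\chi^B$-weighted Euler characteristics. Where $M$ has the expected dimension the characteristic classes drop out. Recall that the maximal isotropic subspaces of a fibre $E_x$ form two families, and that the orientation labels these as positive and negative.

\begin{cor}\label{local}
Assume $n\ge1$. Let $x$ be a general point of a $d$-dimensional irreducible component $M_0$ of $M$. Let $\Lambda^+,\Lambda^-\subset E_x$ be general positive and negative maximal isotropic subspaces. Then the coefficient of $[M_0^{red}]$ in $[M]^{vir}$ is
$$
(-1)^d\Big(e\big(\PP(\Lambda^+),\chi^B_\bp\big)\ -\ e\big(\PP(\Lambda^-),\chi^B_\bp\big)\Big).
$$
\end{cor}

When $d=0$ this gives the contribution of an isolated sheaf $F$. If $F$ is a nonreduced point of $M$, we may split off an acyclic complex and take $E_x$ to be the obstruction space itself. The formula is then the fourfold counterpart of the Milnor number which counts an isolated sheaf on a Calabi-Yau threefold.

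\begin{rmk}
We do not obtain a weight on $M$ that is independent of choices, and by Section \ref{notenough} the local structure of the moduli space cannot supply one. Nor do we prove Hall algebra identities for our weights, so no wall crossing formula is claimed. We work only with schemes.
\end{rmk}

Both formulae rest on Theorem \ref{fourier}: the Behrend-Fantechi cone can be read off from the Fourier transform of a Behrend function. For fourfolds we need a second fact, Proposition \ref{invariance}. It says that the square root Gysin map cannot tell the Chern class of a function on the isotropic cone from that of its Fourier transform, restricted to the same cone.

The closest earlier work is Aluffi's \cite{Al}. He treats the zero scheme of a global section of a bundle on a smooth variety, and proves a formula in the Chow group of that variety which corresponds to Theorem \ref{pot}, with a Segre class of $\bp$ in place of $\chi^B_\bp$. He uses a construction of Callejas-Bedregal, Morgado and Seade \cite{CMS}; for hypersurfaces see also \cite{PP}. Moduli spaces do not come with such a global description. We get round this with Verdier's specialisation \cite{Ve}, which Sch\"urmann \cite{Sc} used similarly for regular embeddings.

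The scheme $\Spec\Sym\Ob$ and its Behrend function were studied by Jiang and Thomas \cite{JT}. Kinjo \cite{Ki} recovered the virtual cycle of a quasi-smooth derived scheme from its sheaf of vanishing cycles, and proposed a conjectural sheaf-theoretic approach to fourfolds. Our Lemma \ref{model} is the numerical shadow of the equivalence between vanishing cycles and microlocalisation \cite{Sf}; we give a direct proof. The Fourier transform we use goes back to Brylinski \cite{Bry}. We know of no earlier form of Theorem \ref{four} or Corollary \ref{local}.

\section{Constructible functions and cones}

All schemes are quasi-projective over $\C$. Let $\CF(Y)$ be the group of integer-valued constructible functions on $Y$, with pushforward $(f_*\phi)(y)=e(f^{-1}(y),\phi)$. By resolution of singularities and induction on dimension, $\CF(Y)$ is generated by the functions $f_*1_B$ with $B$ smooth and $f\colon B\to Y$ proper. Nearly all of our identities will be checked on such generators.

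MacPherson's transformation $c_*\colon\CF(Y)\to A_*(Y)$ \cite{Ma} commutes with proper pushforward. It takes $1_B$ to $c(T_B)\cap[B]$ when $B$ is smooth. For a smooth map $p$, base change on generators gives
\begin{equation}\label{vrr}
c_*(p^*\phi)\ =\ c(T_p)\cap p^*c_*(\phi).
\end{equation}

A function $t\colon Y\to\C$ has a nearby cycle map $\Psi_t\colon\CF(Y)\to\CF(t^{-1}(0))$. For closed $W\subset Y$, the value of $\Psi_t1_W$ at $y$ is the Euler characteristic of the Milnor fibre of $t|_W$ at $y$. We use the following standard facts.
\begin{itemize}
\item $\Psi_t\phi$ depends only on the restriction of $\phi$ to $\{t\ne0\}$. The map $\Psi_t$ commutes with proper pushforward and smooth pullback \cite{Ve}.
\item If $t$ is a monomial in local coordinates, then $\Psi_t1$ vanishes at points lying on two or more components of $t^{-1}(0)$ \cite{AC}.
\item (Verdier \cite{Ve}; see \cite{Ke,Sc} for Chow groups.) The class $c_*(\Psi_t\phi)$ is the specialisation to $t^{-1}(0)$ of $c_*(\phi|_{t\ne0})$.
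\end{itemize}

About the Behrend function \cite{Be} we need two facts. If $p\colon Y'\to Y$ is smooth of relative dimension $m$, then $\chi^B_{Y'}=(-1)^mp^*\chi^B_Y$. If $Y$ is the critical scheme of a function $W$ on a smooth variety $U$, then on $W^{-1}(0)$ we have
\begin{equation}\label{milnor}
\chi^B_Y\ =\ (-1)^{\dim U}\big(1-\Psi_W1_U\big),
\end{equation}
where the left hand side is extended by zero.

Now let $E\to M$ be a vector bundle. We call $\phi\in\CF(E)$ \emph{conic} if it is invariant under scaling by $\C^*$. Such a function amounts to its restriction $\phi_0\in\CF(M)$ to the zero section, together with a function $\overline\phi\in\CF(\PP(E))$.

\begin{defn}
The \emph{Fourier transform} of a conic function $\phi$ is the function on $E^*$ whose value at $y\in E_x^*$ is
$$
(\F\phi)(y)\ =\ e\big(\{v\in E_x:y(v)=0\},\phi\big)\ -\ e\big(\{v\in E_x:y(v)=1\},\phi\big).
$$
\end{defn}

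Suppose that $B$ is smooth, $f\colon B\to M$ is proper, and $K\subset f^*E$ is a subbundle. The total space of $K$ is proper over $E$. We write $\langle B,K\rangle\in\CF(E)$ for the pushforward of $1_K$.

\begin{lem}\label{generators}
The conic functions are generated by the $\langle B,K\rangle$ with $\rk K\le1$. Those supported on a closed cone containing the zero section are generated by the ones for which $K$ maps into that cone. For $K$ of any rank,
$$
\F\langle B,K\rangle\ =\ \langle B,K^\perp\rangle.
$$
In particular $\F\F\phi=\phi$.
\end{lem}

\begin{proof}
A proper map $B\to\PP(E)$ is a proper map $f\colon B\to M$ together with a line subbundle $\ell\subset f^*E$. The pushforward of $1_B$ to $\PP(E)$ corresponds to the conic function $\langle B,\ell\rangle-\langle B,0\rangle$. The functions supported on the zero section are generated by the $\langle B,0\rangle$. This proves the first two claims.

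By Fubini's theorem for Euler characteristics, it is enough to prove the formula when $B$ is a point. Then $(\F1_K)(y)$ is $1-0$ if $y$ annihilates $K$, and $1-1$ if it does not.
\end{proof}

\section{The Behrend function and the normal cone}

Let $M$ have a perfect obstruction theory, and choose a resolution $E_0\to E_1$ of its dual by vector bundles. The intrinsic normal cone $\mathfrak C_M$ of \cite{BF} embeds in $[E_1/E_0]$. Its preimage is a cone $C\subset E_1$, and $[M]^{vir}=0^!_{E_1}[C]$. On the dual side we have
$$
N\ :=\ \Spec\Sym\Ob\ \subset\ E_1^*,\qquad \Ob=\coker(E_0\to E_1).
$$
Let $\nu\in\CF(E_1^*)$ be the extension by zero of $(-1)^{\rk E_0-\rk E_1}\chi^B_N$. It is conic. The complement of the zero section in $N$ is a $\C^*$-bundle over $\bp$, so
\begin{equation}\label{sign}
\overline\nu\ =\ -(-1)^{\rk E_0-\rk E_1}\chi^B_\bp.
\end{equation}

\begin{thm}\label{fourier}
The function $\psi:=\F\nu$ is supported on $C$. It satisfies $\psi_0=\nu_0=1_M$ and
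$$
c_*(\psi)\ =\ c(E_0)\cap[C]\ \in\ A_*(C).
$$
\end{thm}

\begin{exa} \emph{Fat point.}
Let $M\subset\C$ be cut out by $x^k$, with $k\ge2$. Then $N$ is the critical scheme of $yx^k$. By \eqref{milnor}, $\nu$ is $1$ at $y=0$ and $1-k$ elsewhere. So $\psi$ is $1$ at the origin and $k$ elsewhere, and $k$ is indeed the multiplicity of the line $C$.
\end{exa}

We first construct a function on $C$ with the right Chern class, and then compute its Fourier transform.

\subsection{A function on the intrinsic normal cone}
For a closed embedding of $M$ in a smooth $A$, let $t\colon D_{M/A}\to\C$ be the deformation to the normal cone. Its fibre over $0$ is $C_{M/A}$, and the rest is $A\times\C^*$. Put $\psi_{M/A}=\Psi_t1\in\CF(C_{M/A})$. The bundle $T_A$ pulls back to all of $D_{M/A}$, so Verdier's theorem gives
\begin{equation}\label{verdier}
c_*(\psi_{M/A})\ =\ c(T_A)\cap[C_{M/A}].
\end{equation}

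Suppose $A'\to A$ is a smooth map compatible with embeddings of $M$. \'Etale locally it is $A\times\C^m\to A$ with $M\subset A\times\{0\}$, so $D_{M/A'}\to D_{M/A}$ is smooth. Hence $\psi_{M/A'}$ is the pullback of $\psi_{M/A}$. Given two embeddings $A_1,A_2$ of an open subset of $M$, it follows that their functions agree on
$$
C_{M/A_1\times A_2}\ =\ C_{M/A_1}\times_{\mathfrak C_M}C_{M/A_2}.
$$
So the $\psi_{M/A}$ are all pulled back from one function on $\mathfrak C_M$. Let $\psi_C$ be its pullback to $C$.

\begin{lem}\label{chern}
$c_*(\psi_C)=c(E_0)\cap[C]$.
\end{lem}

\begin{proof}
Fix a global embedding $M\subset A$ and put $Y=C\times_{\mathfrak C_M}C_{M/A}$. Then $p\colon Y\to C$ is a $T_A$-torsor and $q\colon Y\to C_{M/A}$ is an $E_0$-torsor. We have $p^*\psi_C=q^*\psi_{M/A}$, so \eqref{vrr} and \eqref{verdier} give
$$
c(T_A)\cap p^*c_*(\psi_C)\ =\ c(E_0)\,c(T_A)\cap[Y].
$$
Now cancel $c(T_A)$. We have $[Y]=p^*[C]$, and $p^*$ is an isomorphism on Chow groups because $p$ is a torsor under a vector bundle.
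\end{proof}

\subsection{The local model}
Let $A$ be smooth, let $V$ be a vector space, and let $M$ be the zero scheme of a map $s\colon A\to V$. Then $C_{M/A}\subset M\times V$. Define $W\colon A\times V^*\to\C$ by $W(x,y)=y(s(x))$.

\begin{lem}\label{model}
The function $\psi_{M/A}$ is conic and equals $1$ on the zero section. On $M\times V^*$ we have $\F\psi_{M/A}=1-\Psi_W1$.
\end{lem}

\begin{proof}
We prove a statement for every $\phi\in\CF(A)$. Let $\widetilde\phi$ be the function on $A\times V\times\C$ which equals $\phi(x)$ at the points $(x,s(x)/t,t)$ with $t\ne0$, and vanishes elsewhere. Put
$$
S(\phi)=\Psi_t\widetilde\phi\ \in\ \CF(M\times V),\qquad
R(\phi)=(\phi-\Psi_W\phi)\big|_{M\times V^*}.
$$
The closure of the set of points $(x,s(x)/t,t)$ is $D_{M/A}$, so $S(1_A)=\psi_{M/A}$. We claim that $S(\phi)$ is conic, that $S(\phi)_0=\phi|_M$, and that $\F S(\phi)=R(\phi)$.

All of these operations commute with pushforward along a proper map $f\colon B\to A$, where $B$ carries the map $s\circ f$. By principalisation of ideals, $\CF(A)$ is generated by functions $f_*1_B$ with $B$ smooth and connected, such that the zero scheme of $s\circ f$ is either $B$ or a divisor with normal crossings support. So we may assume that $\phi=1_A$ and that $s$ has one of these two forms.

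If $s=0$, then $S(1)$ is the indicator function of the zero section and $R(1)=1$. The claim holds.

Otherwise fix $x\in M$. In analytic coordinates $z$ centred at $x$ we have $s=g\cdot\epsilon$, where $g$ is a nonconstant monomial and $\epsilon$ is a nowhere zero $V$-valued function. Let $\ell\subset V$ be the line spanned by $\epsilon(x)$, and let $m=(\Psi_g1)(x)$. Near $x$, the space $D_{M/A}$ consists of the points $(z,u\epsilon(z),t)$ with $tu=g(z)$.

Where $u\ne0$ we have $t=g/u$, so $S(1)=m$. At $u=0$ the Milnor fibre of $t$ has the form $\{z:|z|^2+|g(z)/\delta|^2\le\eta^2\}$. This is star-shaped, so $S(1)=1$ there. Over $x$ we therefore have
$$
S(1)=m1_\ell+(1-m)1_{\{0\}},\qquad \F S(1)=m1_{\ell^\perp}+(1-m).
$$

On the other side $W=g\cdot w$, where $w=y(\epsilon(z))$ can be taken as one of the coordinates along with $z$. At points with $w\ne0$ we get $R(1)=1-m$. Points with $w=0$ lie on at least two components of $W^{-1}(0)$, so there $R(1)=1$. Over $x$ the locus $w=0$ is $\ell^\perp$, so $R(1)=\F S(1)$.
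\end{proof}

\subsection{Proof of Theorem \ref{fourier}}
It is enough to show that $\psi_C$ is conic, that it equals $1$ on the zero section, and that $\F\psi_C=\nu$. For then $\psi=\psi_C$ by Lemma \ref{generators}, and Lemma \ref{chern} applies. Moreover $(\F\phi)_0=\phi_0$ for all conic $\phi$, as one sees on generators, so $\nu_0=1$.

These three statements are local on $M$. Near a point $x$, the obstruction theory with its resolution comes from a local model, as we now recall. Embed an affine neighbourhood of $x$ in a smooth $A$ of dimension $\dim T_xM$, with ideal $I$. After shrinking, $E_1^*\to E_0^*$ is the sum of an acyclic complex $\O^m\to\O^m$ and a complex $V^*\otimes\O\to G$ whose differential vanishes at $x$. Represent the obstruction theory by a map from the second summand to $I/I^2\to\Omega_A|_M$.

This map is an isomorphism on $h^0$, so $G\to\Omega_A|_M$ is an isomorphism near $x$. It is onto on $h^{-1}$, so $V^*\otimes\O\to I/I^2$ is onto. Lifting the latter gives $s\colon A\to V$ with zero scheme $M$ near $x$. Finally we replace $(A,V,s)$ by $(A\times\C^m,V\oplus\C^m,s\oplus\operatorname{id})$ to account for the acyclic summand.

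Now $E_0\to E_1$ is $ds\colon T_A|_M\to V\otimes\O_M$, and $C\to\mathfrak C_M$ is $C_{M/A}\to\mathfrak C_M$. So $\psi_C=\psi_{M/A}$. The scheme $N$ is defined in $A\times V^*$ by $s=0$ and $y\circ ds=0$, so it is the critical scheme of $W$. By \eqref{milnor} we get $\nu=1-\Psi_W1$ on $M\times V^*$. Lemma \ref{model} finishes the proof. \hfill$\square$

\section{Perfect obstruction theories and threefolds}

\subsection{Why the moduli space is not enough}\label{notenough}
Take $X=\PP^3$, $\beta=4[\text{line}]$ and $n=-2$. A Cohen-Macaulay curve of degree $4$ has genus at most $3$, with equality only for plane quartics. So $M=P_{-2}(X,\beta)$ is the space of plane quartics $C$, which has dimension $17$. It is smooth, since $N_C=\O_C(1)\oplus\O_C(4)$ has $17$ sections. The virtual dimension is $16$, and $\Ob$ is the line bundle with fibres $H^1(N_C)=H^1(\O_C(1))$.

Impose $3$ general points and $10$ general lines. The points fix the plane, so the cut down space $Z$ is the pencil of quartics through $13$ general points of that plane. It is a reduced $\PP^1$, cut out transversally. The universal curve over $Z$ has bidegree $(4,1)$ in $\PP^2\times\PP^1$, so its relative dualising sheaf is $\O(1,1)$. By duality $\Ob|_Z=\O_{\PP^1}(-1)$, and the invariant is $-1$.

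An integer weight determined by the local structure of $Z$, even together with its obstruction bundle, is constant on $Z$. It therefore gives an even number, and cannot compute this invariant.

\subsection{The simplest identity}
If $M$ is smooth with obstruction bundle $V$, then $\bp=\PP(V^*)$, and Theorem \ref{pot} reduces to
\begin{equation}\label{simple}
\pi_*\Big(\frac{c(T_\pi)}{1+h}\Big)\ =\ 1-\frac{c_{top}(V)}{c(V)}\,.
\end{equation}
This identity appears in \cite{Al}. To check it, let $V$ have Chern roots $v_1,\ldots,v_r$, with $r\ge1$. (For $r=0$ both sides vanish.) Then
$$
c(T_\pi)\ =\ \prod_i(1+h-v_i)\ =\ (-1)^rc_{top}(V)+(1+h)R(h),
$$
where $R$ is monic of degree $r-1$. Now use $\pi_*R(h)=1$ and $\pi_*(1+h)^{-1}=(-1)^{r-1}c(V)^{-1}$.

\subsection{The general case}
\begin{lem}\label{gysin}
Let $\phi$ be a conic function on a bundle $E\to M$, and let $\pi\colon\PP(E^*)\to M$ be the projection. Then
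$$
c(E)^{-1}\cap0_E^!\,c_*(\phi)\ =\ c_*(\phi_0)-\pi_*\Big(\frac1{1+h}\cap c_*\big(\overline{\F\phi}\big)\Big).
$$
\end{lem}

\begin{proof}
By Lemma \ref{generators} we may take $\phi=\langle B,K\rangle$. Put $V=f^*E/K$. The left hand side is the pushforward from $B$ of
$$
\frac{c(T_B)\,c(K)\,c_{top}(V)}{c(f^*E)}\cap[B]\ =\ c(T_B)\,\frac{c_{top}(V)}{c(V)}\cap[B].
$$
On the right, $\phi_0=f_*1_B$, and $\overline{\F\phi}$ is the pushforward of $1$ from $\PP(K^\perp)=\PP(V^*)$. So the two sides agree by \eqref{simple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
Apply Lemma \ref{gysin} to $\psi$ on $E_1$. By Theorem \ref{fourier} the left hand side is $c(E_0)c(E_1)^{-1}\cap[M]^{vir}$. On the right we have $\psi_0=1_M$, and $\overline{\F\psi}=\overline\nu=-(-1)^d\chi^B_\bp$ by \eqref{sign}.
\end{proof}

\begin{rmk}
If $M$ is projective, the degree of the left hand side of Theorem \ref{pot} is the virtual Euler characteristic of \cite{FG}. So the term coming from $\bp$ is its difference from $e(M)$. Up to sign, these are the two numbers that Jiang and Thomas \cite{JT} obtain by localising on $N$ in different ways. The discrepancy between them is thus a contribution from the divisor at infinity of $N$.
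\end{rmk}

\subsection{Insertions}\label{insertions}
It remains to turn Chern classes into Euler characteristics.

\begin{lem}\label{cut}
Let $\phi\in\CF(Y)$, and let $D$ be a general member of a base point free linear system on $Y$, of class $l$. Then
$$
c_*(\phi\cdot1_D)\ =\ \frac l{1+l}\cap c_*(\phi).
$$
\end{lem}

\begin{proof}
Take $\phi=f_*1_B$. By Bertini's theorem $f^{-1}(D)$ is a smooth divisor, possibly empty. The formula is then adjunction on $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
The Chow form of $\mathbb F$ with respect to $H_i$ defines a morphism from $M$ to a projective space \cite{KM}. Under it, $\O(1)$ pulls back to the determinant of $R\pi_{M*}\big(\mathbb F\otimes(\O-\O(-H_i))^2\big)$. By Grothendieck-Riemann-Roch this has class $l_i=\mu(H_i^2)$. The hyperplanes pull back to the linear system of the Introduction.

Cap Theorem \ref{pot} with $\prod_il_i/(1+l_i)$ and take degrees. Since $[M]^{vir}$ has dimension $d$, the left hand side becomes $\int_{[M]^{vir}}l_1\cdots l_d$. By Lemma \ref{cut} the right hand side becomes
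$$
e(Z)\ +\ (-1)^d\int_\bp\frac1{1+h}\cap c_*\big(\chi^B_\bp\cdot1_{\pi^{-1}(Z)}\big).
$$
Write $h=a-b$, where $a=c_1(\O_\bp(1)\otimes\pi^*L)$ and $b=c_1(\pi^*L)$ are base point free classes. With $x=a/(1+a)$ and $y=b/(1+b)$ we find
$$
\frac1{1+h}\ =\ \frac{(1-x)(1-y)}{1-2y+xy}\,.
$$
By Lemma \ref{cut} again, the monomial $x^iy^j$ contributes $e(\bp_{ij},\chi^B_\bp)$. This proves the formula.

For other insertions we proceed as follows. Let $Y$ be projective, let $\phi\in\CF(Y)$, and let $\tau$ be a polynomial in the Chern classes of some vector bundles on $Y$. Let $g\colon Y'\to Y$ be the fibre product of their complete flag bundles. There is a monomial $\omega$ in the Chern roots such that $g_*(\omega\cap g^*\alpha)=\alpha$ for all $\alpha$. So by \eqref{vrr},
\begin{equation}\label{flag}
\int_Y\tau\cap c_*(\phi)\ =\ \int_{Y'}\frac{\omega\cdot g^*\tau}{c(T_g)}\cap c_*(g^*\phi).
\end{equation}
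The fraction is a polynomial in first Chern classes of line bundles. Write each of these as a difference of very ample classes $l$. Substitute $l=z+z^2+\cdots$, where $z=l/(1+l)$, and expand. By Lemma \ref{cut}, each monomial in the variables $z$ contributes the $\phi$-weighted Euler characteristic of a general complete intersection in $Y'$.

Finally, a rational algebraic class $T$ on $X$ equals $\ch(V)\operatorname{td}(X)$ for some $V\in K(X)\otimes\Q$. If $T$ is homogeneous, its descendants are the components of $\ch R\pi_{M*}(\mathbb F\otimes V)$. They are therefore rational polynomials in Chern classes of vector bundles on $M$. If $\tau$ is a product of descendants of total complex degree $d$, cap Theorem \ref{pot} with $\tau$ and apply \eqref{flag} to the two terms on the right.
\end{proof}

\section{Calabi-Yau fourfolds}

We keep the notation of Theorem \ref{four} and use $\Z[\frac12]$ coefficients. All we need from \cite[Section 4]{OT} is the following. The truncation $T\to E$ is the dual of a perfect obstruction theory on $M$. Its cone $C\subset E$ lies in the cone $\widehat Q\subset E$ of isotropic vectors. The virtual cycle is
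$$
[M]^{vir}\ =\ \sz[C],\qquad\text{where}\quad \sz\colon A_*(\widehat Q)\to A_{*-n}(M)
$$
is the square root Gysin map. So the results apply to any scheme with these data, whether or not it parameterises sheaves.

For an isotropic subbundle $K$, orient $K^\perp\!/K$ so that a maximal isotropic $\Lambda\supset K$ has the same sign as $\Lambda/K$. Then
\begin{equation}\label{reduce}
\se(E)\ =\ c_{top}(K)\,\se(K^\perp\!/K).
\end{equation}
If $K$ is maximal, the last factor is its sign $\pm1$.

The map $\sz$ is the square root Euler class localised by the tautological section. It commutes with proper pushforward and with Chern classes, and it satisfies the localised form of \eqref{reduce}; see \cite[Section 3]{OT} and \cite{KP}. In particular it takes the total space of an isotropic subbundle $K$ to $\se(K^\perp\!/K)$. So for isotropic $K\subset f^*E$,
\begin{equation}\label{onK}
\sz c_*\langle B,K\rangle\ =\ f_*\big(c(T_B)\,c(K)\,\se(K^\perp\!/K)\cap[B]\big).
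\end{equation}

\subsection{Quadric bundles}
Write $\zeta=\se(\ell^\perp\!/\ell)$ on $Q$.

\begin{lem}\label{explicit}
For any conic function $\phi$ on $\widehat Q$,
$$
\sz c_*(\phi)\ =\ \se(E)\cap c_*(\phi_0)+\rho_*\big(\zeta\cap c_*(\overline\phi)\big).
$$
\end{lem}

\begin{proof}
For $\phi=\langle B,0\rangle$ this is \eqref{onK}. For $\phi=\langle B,\ell\rangle-\langle B,0\rangle$, equations \eqref{reduce} and \eqref{onK} show that the left hand side is the pushforward of
$$
c(T_B)\big((1+c_1(\ell))\zeta-c_1(\ell)\zeta\big)\cap[B]\ =\ c(T_B)\,\zeta\cap[B].
$$
So is the right hand side. By Lemma \ref{generators} these two cases suffice.
\end{proof}

\begin{lem}\label{vanish}
Let $\rho\colon Q\to B$ be the quadric bundle of an $SO(2m,\C)$ bundle $E$ on a smooth $B$, with $m\ge1$. Then $\rho_*\big(c(T_\rho)\,\zeta\big)=0$.
\end{lem}

\begin{proof}
Let $h=-c_1(\ell)$. The bundle $T_\rho$ has rank $2m-2$ and total Chern class $c(E\otimes\ell^{-1})/(1+2h)$. So $c(T_\rho)$ is a polynomial in $h$ of degree at most $2m-2$, with coefficients pulled back from $B$. It is therefore enough to show that $\rho_*(h^j\zeta)=0$ for $0\le j\le2m-2$.

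By \eqref{reduce} we have $h\zeta=-\rho^*\se(E)$. For $j\ge1$ this gives $\rho_*(h^j\zeta)=-\se(E)\rho_*(h^{j-1})$, which vanishes because $j-1$ is less than the fibre dimension $2m-2$. If $m\ge2$, then $\rho_*\zeta=0$ for the same reason, since $\zeta$ has degree $m-1$. If $m=1$, then $Q$ is two copies of $B$, on which $\zeta$ is $+1$ and $-1$.
\end{proof}

\subsection{Fourier invariance}
Since $E\cong E^*$, the Fourier transform acts on conic functions on $E$. It does not preserve the property of being supported on $\widehat Q$, so we restrict it.

\begin{prop}\label{invariance}
For any conic function $\phi$ supported on $\widehat Q$,
$$
\sz c_*\big((\F\phi)|_{\widehat Q}\big)\ =\ \sz c_*(\phi).
$$
\end{prop}

\begin{proof}
By Lemma \ref{generators} we may take $\phi=\langle B,K\rangle$ with $K$ isotropic. Then $(\F\phi)|_{\widehat Q}$ is the pushforward of the indicator function of the set of isotropic vectors in $K^\perp$. If $K^\perp=K$, this is $\phi$.

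Otherwise let $\rho'\colon Q'\to B$ be the quadric bundle of $K^\perp\!/K$, with tautological line $\ell'$ and class $\zeta'$. Let $K'\subset\rho'^*K^\perp$ be the preimage of $\ell'$. It is isotropic, and $\se(K'^\perp\!/K')=\zeta'$. An isotropic vector of $K^\perp$ which is not in $K$ lies in exactly one fibre of $K'$. Hence
$$
(\F\phi)|_{\widehat Q}-\phi\ =\ \langle Q',K'\rangle-\langle Q',\rho'^*K\rangle.
$$
By \eqref{onK} and \eqref{reduce}, the map $\sz c_*$ takes the right hand side to the pushforward of
$$
c(T_{Q'})\,c(K)\big((1+c_1(\ell'))\zeta'-c_1(\ell')\zeta'\big)\cap[Q']\ =\ c(T_B)\,c(K)\,c(T_{\rho'})\,\zeta'\cap[Q'].
$$
This pushes forward to zero on $B$, by Lemma \ref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Apply Theorem \ref{fourier} with $E_0=T$ and $E_1=E$. The function $\psi$ is supported on $C\subset\widehat Q$, and $\F\psi=\nu$. So Proposition \ref{invariance} gives
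$$
c(T)\cap[M]^{vir}\ =\ \sz c_*(\psi)\ =\ \sz c_*\big(\nu|_{\widehat Q}\big).
$$
Expand the last term by Lemma \ref{explicit}. We have $\nu_0=1_M$. Since $E$ has even rank, \eqref{sign} gives $\overline\nu=-(-1)^{\rk T}\chi^B_\bp$.
\end{proof}

\begin{rmk}
On the bundle of complete isotropic flags of an orthogonal bundle, $\se$ becomes the Euler class of a positive maximal isotropic subbundle. Once $2$ is inverted, this flag bundle carries a class $\omega$ as in \eqref{flag} \cite{EG}. So for projective $M$ the procedure of Section \ref{insertions} applies to both terms of Theorem \ref{four}. It writes the integral over $[M]^{vir}$ of any Chern class insertion as a rational combination of ordinary and $\chi^B$-weighted Euler characteristics.
\end{rmk}

\subsection{Multiplicities}
\begin{proof}[Proof of Corollary \ref{local}]
Theorem \ref{four} is compatible with restriction to open sets, so we may assume that $M^{red}=M_0^{red}$ is smooth. Write $\chi^B_\bp|_Q$ as a combination of functions $f_*1_B$. Shrink $M$ until each $B$ is smooth over $M^{red}$. In dimension $d$ the term $\se(E)\cap c_*(1_M)$ contributes nothing, because $n\ge1$. The other term can be computed on a fibre. So the coefficient we want is
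\begin{equation}\label{fibre}
-(-1)^{\rk T}\int_{Q_x}\zeta\cap c_*(\phi),\qquad \phi=\chi^B_\bp|_{Q_x}.
\end{equation}

We claim that for any constructible function $\phi$ on the quadric $Q_x$,
\begin{equation}\label{rulings}
e\big(\PP(\Lambda^+),\phi\big)-e\big(\PP(\Lambda^-),\phi\big)\ =\ (-1)^{n-1}\int_{Q_x}\zeta\cap c_*(\phi).
\end{equation}
Since $d=\rk T-n$, this and \eqref{fibre} prove the Corollary. For $n=1$ the quadric is the two points $\PP(\Lambda^\pm)$, on which $\zeta=\pm1$, and the claim is clear.

Let $n\ge2$, so that $SO(E_x)$ acts transitively on $Q_x$. Let $\iota_\pm$ be the inclusions of $\PP(\Lambda^\pm)$, with normal bundles $N_\pm$. Put $\gamma_\pm=\iota_{\pm*}\big(c(N_\pm)^{-1}\big)\in H^*(Q_x,\Q)$. For $\phi=f_*1_B$, Kleiman's theorem makes $f$ transverse to a general $\PP(\Lambda^\pm)$. Gauss-Bonnet on the preimage then gives
$$
e\big(\PP(\Lambda^\pm),\phi\big)\ =\ \int_{Q_x}\gamma_\pm\cap c_*(\phi),
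$$
and by linearity this holds for all $\phi$.

A reflection of $E_x$ exchanges $\gamma_+$ and $\gamma_-$. It acts trivially on cohomology outside the middle degree. So $\gamma_+-\gamma_-=[\PP(\Lambda^+)]-[\PP(\Lambda^-)]$.

Two general members of the same ruling meet in a point if $n$ is odd, and are disjoint if $n$ is even. For opposite rulings it is the other way round. So $\gamma_+-\gamma_-$ has degree $\pm(-1)^{n-1}$ on $\PP(\Lambda^\pm)$. On the other hand $\zeta$ restricts to $\pm c_{n-1}(\Lambda^\pm/\ell)$ on $\PP(\Lambda^\pm)$, which has degree $\pm1$. The two rulings span the middle homology, so $\gamma_+-\gamma_-=(-1)^{n-1}\zeta$. This proves \eqref{rulings}.
\end{proof}

\begin{exa} \emph{Fat point again.}
Let $E=\Lambda^+\oplus\Lambda^-$ be a hyperbolic plane, and let $M\subset\C$ be cut out by the isotropic section $(x^k,0)$. Then $\bp\subset\C\times\PP^1$ has equations $x^k=0=x^{k-1}y$, where $y=0$ is the point $\PP(\Lambda^+)$. Its Behrend function is $1$ at that point and $1-k$ elsewhere. Corollary \ref{local} gives $1-(1-k)=k$, the length of $M$. Reversing the orientation exchanges the two terms and gives $-k$.
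\end{exa}

\end{document}
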